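# The Karmarkar–Karp differencing method up to polynomial factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest differencing method of Karmarkar and Karp splits $n$ numbers into two sets of nearly equal sum by repeatedly replacing the two largest numbers with their difference. Yakir proved in 1996 that on uniform random inputs the expected discrepancy is $n^{-\Theta(\log n)}$. In 2008 Boettcher and Mertens predicted, from a nonrigorous rate equation, that it is $n^{-(c+o(1))\log n}$ with $c=1/(2\log 2)$.

We prove this prediction and determine the discrepancy up to polynomial factors: it is $n^{-\frac12\log_2 n+\log_2\log n+O(1)}$, in expectation and with high probability. The same formula holds in probability for every nonincreasing log-concave input density, and hence for Gaussian inputs. We view the algorithm as a coalescence process and, as in the work of Schramm and of Loh and Lubetzky, express our estimates through the Laplace transform of an entire empirical distribution.

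## 1. Introduction

The number partitioning problem asks for a split of $n$ positive numbers into two sets whose sums are as close as possible. The *largest differencing method* (LDM) of Karmarkar and Karp [3] repeats the following round until one number is left:

1. Remove the two largest numbers $a\ge b$ from the list.
2.  Insert $a-b$ into the list.

Each number in the list stands for a cluster of inputs, already split into two sides, and records the imbalance of that split. A round merges the two most unbalanced clusters, placing the heavy side of one with the light side of the other. The last number, denoted $L_n$, is therefore the discrepancy of a partition of all the inputs.

Karmarkar and Karp showed that a modified algorithm achieves discrepancy $n^{-\Omega(\log n)}$ on random inputs, and conjectured the same for LDM. Yakir [9] confirmed this for independent uniform inputs, proving that $\mathbb E L_n=n^{-\Theta(\log n)}$. The constant in the exponent was left open.

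Boettcher and Mertens [1] approximated the algorithm by a nonlinear rate equation, and that equation by a recursion of Fibonacci type. This led them to predict that
$$\lim_{n\to\infty}\frac{\log(1/\mathbb E L_n)}{\log^2 n}=\frac1{2\log 2}=0.7213\ldots\tag{1.1}$$
They also found finite-size corrections large enough to make the limit hard to identify by simulation. To our knowledge, even the existence of the limit has not been proved before.

### 1.1. New results

We establish (1.1) together with the next term of the expansion. Logarithms are natural unless a base is shown. Set
$$\Psi(n)=\frac{\log^2 n}{2\log 2}-\frac{\log n\,\log\log n}{\log 2}.$$

**Theorem 1.1.** *For independent inputs uniform on $[0,1]$,*
$$\mathbb E L_n=e^{-\Psi(n)+O(\log n)}=n^{-\frac12\log_2n+\log_2\log n+O(1)}.$$
*Moreover, for every $A>0$ there is a $C$ such that, for all large $n$,*
$$\mathbb P\big(|\log(1/L_n)-\Psi(n)|>C\log n\big)\le n^{-A}.$$

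Neither term of $\Psi$ is special to the uniform law. Recall that the hazard rate of a density $f$ is $f(x)/\int_x^\infty f$.

**Theorem 1.2.** *Let the inputs be independent with a common density on $(0,\infty)$ that is nonincreasing and has a nondecreasing hazard rate on its support. For every $\varepsilon>0$ there is a $C$ such that, for all large $n$,*
$$\mathbb P\big(|\log(1/L_n)-\Psi(n)|>C\log n\big)\le \varepsilon .$$

Every nonincreasing log-concave density qualifies. In particular the theorem covers absolute values of Gaussians; signs play no role in partitioning. We do not identify the coefficient of $\log n$ in either theorem.

### 1.2. Related work

The optimal partition of $n$ uniform numbers has median discrepancy of order $\sqrt n\,2^{-n}$ [4], far below what any known efficient algorithm achieves. Evidence that such a gap is inherent comes from the geometry of near-optimal partitions [2] and from reductions from lattice problems [8]. Both works use the Karmarkar–Karp bound as their algorithmic benchmark.

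The order in which differences are taken matters greatly. Lueker [6] showed that differencing all consecutive pairs of the sorted list in each phase gives only order $1/n$.

The closest works to ours are [9] and [1]. From the former we take the description of LDM by independent exponential spacings, Lemma 2.1(i). The Fibonacci-type recursion in (2.2) is essentially the one proposed in the latter, and both terms of $\Psi$ arise from its asymptotic expansion. Our contribution is to prove that the algorithm follows this recursion up to a polynomial factor.

### 1.3. Main techniques

In Yakir's description, the difference created when $s$ numbers remain is conditionally exponential with a random rate $\mu_s$. The task is to find how fast these rates grow. No single parameter governs this, since each rate is a sum over a random set of earlier rates.

Loh and Lubetzky [5] met a similar obstacle in a distributed coalescence protocol. Building on an idea of Schramm, they encoded the whole cluster-size distribution by its Laplace transform and read off the next round from evaluations at a scale set by the process itself. Our estimates can be expressed through a similar transform of the distribution of the rates.

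**Definition 1.3.** For a set $I$ of rounds and $x>0$, let
$$F_I(x)=\sum_{s\in I}e^{-\mu_s x}.$$

When $x$ is the largest number in the list, $F_I(x)$ estimates how many differences from $I$ have been used up, and $-F_I'(x)$ estimates their contribution to the current rate. The differences are strongly dependent, as later ones are functions of earlier ones. Nevertheless, for each fixed $x$ we find a filtration in which their comparisons with $x$ have exactly the probabilities suggested by $F_I$.

The remaining difficulty is that a long stretch of nearly equal rates could inflate $-F_I'(x)$ by an unbounded factor. We control such stretches by a second-order quantity, the square of the current rate times the largest number, and bound it jointly with the rate. Its role resembles that of the susceptibility in [5].

### 1.4. Organization

Section 2 introduces the exponential model and its analytic approximation. Section 3 bounds the output of this model from above, and Section 4 gives the matching lower bound. Section 5 transfers both bounds to independent inputs.

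## 2. The exponential model and its analytic approximation

*Stage $\kappa$* is the moment at which $\kappa$ numbers $S_1<\dots<S_\kappa$ are alive. Put $S_0=0$ and $x_\kappa=S_\kappa$. *Round $\kappa$* leads from stage $\kappa$ to stage $\kappa-1$ and creates the difference $Y_\kappa=S_\kappa-S_{\kappa-1}$. Thus indices decrease with time, and the output is $L=Y_2$. Neither the largest nor the second largest alive number increases with time.

In the *exponential model* the initial spacings $S_i-S_{i-1}$ are independent exponentials with deterministic rates satisfying
$$\lambda_n=1,\qquad 0\le\lambda_i-\lambda_{i+1}\le1\quad(i<n).$$
We call such rates *admissible*. Sections 2–4 concern this model only, and all bounds there are uniform over admissible rates. Ties have probability zero and are ignored.

### 2.1. Weights

Give the $i$th smallest input the *birth weight* $\lambda_i-\lambda_{i+1}$, where $\lambda_{n+1}=0$. These weights lie in $[0,1]$, and the largest input has weight 1.

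Let $\mu_\kappa$ be the weight of the largest number at stage $\kappa$. In round $\kappa\ge3$ we update the weights as follows:

- The third largest number absorbs the weights of the two removed numbers.
- The new number $Y_\kappa$ receives the birth weight $\mu_\kappa$.

At any stage, write $w_i$ for the current weight of $S_i$ and call $\lambda_i=w_i+\dots+w_\kappa$ its *rate*.

Let $\mathcal F_\kappa$ be generated by the ranks at which $Y_n,\dots,Y_{\kappa+1}$ were inserted. The weights at stage $\kappa$ are $\mathcal F_\kappa$-measurable. For $x>0$, let $\mathcal G^x_\kappa$ record in addition which inputs and which of $Y_n,\dots,Y_{\kappa+1}$ exceed $x$. Call round $\kappa$ *$x$-valid* if $S_{\kappa-1}>x$ at stage $\kappa$. This event belongs to $\mathcal G^x_\kappa$.

**Lemma 2.1.** *Let $2\le\kappa\le n$.*

*(i) (Yakir [9].) Given $\mathcal F_\kappa$, the spacings at stage $\kappa$ are independent exponentials with rates $\lambda_1,\dots,\lambda_\kappa$. In particular, $Y_\kappa$ has rate $\mu_\kappa$.*

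*(ii) Given $\mathcal G^x_\kappa$, on the event that round $\kappa$ is $x$-valid, $Y_\kappa$ is exponential with rate $\mu_\kappa$.*

*Proof.* Part (i) says that $(S_1,\dots,S_\kappa)$ has conditional density proportional to $\exp(-\sum w_iS_i)$ on $\{0<S_1<\dots<S_\kappa\}$. This holds at stage $n$.

Assume it at a stage $\kappa\ge3$, and substitute $S_{\kappa-1}=S_{\kappa-2}+Z$ and $S_\kappa=S_{\kappa-1}+Y_\kappa$. Then
$$\sum_i w_iS_i=\sum_{i\le\kappa-3}w_iS_i+(w_{\kappa-2}+w_{\kappa-1}+w_\kappa)S_{\kappa-2}+(w_{\kappa-1}+w_\kappa)Z+\mu_\kappa Y_\kappa .$$
Both $Z$ and $Y_\kappa$ range freely over $(0,\infty)$. Integrating out $Z$ and fixing the rank of $Y_\kappa$ gives the required density at stage $\kappa-1$.

For (ii), we claim that on each atom of $\mathcal G^x_\kappa$ where round $\kappa$ is $x$-valid, the density has the same form, restricted to a region
$$0<S_1<\dots<S_j<x<S_{j+1}<\dots<S_\kappa,\qquad j\le\kappa-2.$$
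This is clear at stage $n$. If round $\kappa-1$ is $x$-valid, then at least three numbers exceeded $x$ at stage $\kappa$, so $j\le\kappa-3$. The restriction then involves neither $Z$ nor $Y_\kappa$, and the computation above applies. Revealing the rank of $Y_\kappa$ and whether $Y_\kappa>x$ gives a region of the same form, which proves the claim.

Since $j\le\kappa-2$, the restriction does not involve the top spacing, and (ii) follows. ∎

Call a stage $\kappa<n$ *stalled* if $Y_{\kappa+1}$ is its largest number. All other stages, including stage $n$, are *regular*.

**Lemma 2.2.** *We have $1=\mu_n\le\mu_{n-1}\le\dots\le\mu_2$, with $\mu_\kappa=\mu_{\kappa+1}$ if stage $\kappa$ is stalled. At a regular stage $\kappa\ge2$ the following hold.*

*(i) All removed numbers exceed $x_\kappa$, and $\lambda_i\le(\kappa-i+1)\mu_\kappa$ for every $i$.*

*(ii) The current rate satisfies*
$$\mu_\kappa\le n+\sum_{s>\kappa}\mu_s\mathbf 1_{\{Y_s\ge x_\kappa\}},\tag{2.1}$$
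$$\mu_\kappa\ge1+\sum_{s=2\kappa}^n\mu_s.\tag{2.2}$$

*Proof.* The number that absorbs weight in a round is the largest at the next stage if that stage is regular, and the second largest otherwise. This gives the first assertion.

It also shows that an absorbing number is always removed in the next round. Hence at a regular stage the largest number carries its own birth weight and those of all removed numbers. Every other alive number carries only its birth weight, which is at most $\mu_\kappa$. This gives the bound on $\lambda_i$.

If $\kappa<n$ is regular, then $x_\kappa$ was the third largest number at stage $\kappa+1$. Since the second largest number never increases, all removed numbers exceed $x_\kappa$. This completes (i) and proves (2.1).

Finally, $\mu_\kappa$ is the sum of $2(n-\kappa)+1$ birth weights. One belongs to the largest input, and at least $n-2\kappa+1$ belong to differences. The earliest differences have the smallest birth weights, and (2.2) follows. ∎

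### 2.2. The analytic approximation

This subsection is heuristic and is not used in the proofs.

Let $F=F_I$ with $I=\{\kappa+1,\dots,n\}$. Once nearly all inputs have been removed, about $n-2\kappa$ differences exceed $x_\kappa$. Since $Y_s$ has rate $\mu_s$, Lemma 2.2 suggests the closed system
$$F(x_\kappa)\approx n-2\kappa,\qquad \mu_\kappa\approx-F'(x_\kappa).$$

Suppose that near $s=2\kappa$ the rates change by a constant factor every $d$ rounds. The first equation then places $x_\kappa$ at order $1/\mu_{2\kappa}$, and the second makes $\mu_\kappa$ of order $d\,\mu_{2\kappa}$. Consistency requires $\kappa/d$ to be of order $\log d$, so $d$ is of order $\kappa/\log\kappa$. Multiplying these factors over dyadic values of $\kappa$ gives $e^{\Psi(n)+O(\log n)}$.

## 3. Upper bound on the expected output

In this section we prove the following bound.

**Proposition 3.1.** *There is an absolute constant $C$ such that $\mathbb E L\le n^Ce^{-\Psi(n)}$ for all large $n$.*

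At regular stages, (2.2) already gives the required growth. The only danger is a long run of stalled stages, in which one outlier consumes many numbers while the rate stays fixed.

**Lemma 3.2.** *Let $\ell\ge1$ be an integer. With probability at least $1-ne^{-\ell}$, there are no $\ell$ consecutive stalled stages among the stages $\kappa\ge9\ell$.*

*Proof.* If such a run exists, then some regular stage $\kappa\ge9\ell$ is followed by $\ell$ stalled stages. In terms of the list at stage $\kappa$, this forces
$$Y_\kappa>S_{\kappa-2}+\dots+S_{\kappa-\ell-1}\ge\ell S_{\kappa-\ell-1}.$$
By Lemmas 2.1(i) and 2.2(i), the conditional probability of this given $\mathcal F_\kappa$ is at most
$$\prod_{i\le\kappa-\ell-1}\frac{\lambda_i}{\lambda_i+\ell\mu_\kappa}\le\prod_{r=\ell+2}^{\kappa}\frac r{r+\ell}=\prod_{m=0}^{\ell-1}\frac{\ell+2+m}{\kappa+1+m}\le\Big(\frac{3\ell}\kappa\Big)^\ell\le e^{-\ell}.$$
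A union bound over $\kappa$ completes the proof. ∎

*Proof of Proposition 3.1.* Take $\ell=\lceil\log^2n\rceil$ and assume the event of Lemma 3.2. For each $9\ell\le\kappa\le n$ there is a regular stage in $[\kappa,\kappa+\ell)$. By (2.2) and monotonicity,
$$\mu_\kappa\ge1+\sum_{s=2\kappa+2\ell}^n\mu_s .\tag{3.1}$$

We deduce that for all $j\ge1$ and all such $\kappa$,
$$\mu_\kappa\ge f_j(\kappa):=\frac{\big(n-2^j(\kappa+2\ell)\big)_+^j}{j!\,2^{j(j-1)/2}}.$$
The case $j=1$ follows from (3.1) and $\mu_s\ge1$. For the induction step, $f_j$ is nonincreasing and vanishes beyond $n$. Hence the sum in (3.1) is at least $\int_{2\kappa+2\ell}^\infty f_j=f_{j+1}(\kappa)$.

Choose $\kappa=9\ell$ and $j=\lfloor\log_2(n/(22\ell))\rfloor$, so that $j=\log_2n-O(\log\log n)$. Then
$$\log\mu_2\ge j\log\frac n2-\frac{j^2\log2}{2}-j\log j\ge\Psi(n)-O(\log n).$$

The event of Lemma 3.2 belongs to $\mathcal F_2$, and $\mathbb E[L\mid\mathcal F_2]=1/\mu_2\le1$. Therefore
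$$\mathbb EL\le e^{-\Psi(n)+O(\log n)}+ne^{-\log^2n}.$$
Since $\Psi(n)\le\log^2n$, the proposition follows. ∎

## 4. A matching lower bound via the Laplace transform

We now show that the rates cannot grow much faster than (2.2) requires.

**Proposition 4.1.** *For every $A>0$ there is a $C$ such that $\mathbb P(L<n^{-C}e^{-\Psi(n)})\le n^{-A}$ for all large $n$.*

Throughout this section,
$$\ell=\lceil2(A+6)\log n\rceil,\qquad\kappa_0=16\ell,$$
and $n$ is large in terms of $A$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$.

### 4.1. Proof of Proposition 4.1 via three key lemmas

The first lemma is the rigorous form of the approximation in Section 2.2.

**Lemma 4.2.** *Fix $x>0$ and an interval $I$ of rounds. With probability at least $1-2e^{-\ell}$, either some round of $I$ is not $x$-valid, or both*
$$\#\{s\in I:Y_s<x\}\le2\big(|I|-F_I(x)\big)+\ell\tag{4.1}$$
*and*
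$$\sum_{s\in I}\mu_sx\,\mathbf 1_{\{Y_s>x\}}\le2F_I(x/2)+2\ell.\tag{4.2}$$

The second lemma says that the rates can stay small for long only if the largest number is large.

**Lemma 4.3.** *With probability at least $1-2n^2e^{-\ell}$, for all $\kappa_0\le u\le n$ and all $y>0$,*
$$\#\{s:\kappa_0\le s\le u,\ \mu_s\le y\}\le2yx_u+7\ell.\tag{4.3}$$

Put $\eta=n^{-2}e^{-\ell/2}$ and $\Gamma=\{e^{-j\eta}:1\le j\le3n/\eta\}$. Call a run of the process *typical* if:

- **(T1)** $e^{-\ell/2}\le\mu_sY_s\le\ell$ for every round $s$;
- **(T2)** $x_n\le n\ell$, and fewer than $\ell$ inputs are smaller than $1/n$;
- **(T3)** the conclusion of Lemma 4.2 holds for every $x\in\Gamma$ and every interval $I$;
- **(T4)** the conclusion of Lemma 4.3 holds.

Each $\mu_sY_s$ is a standard exponential, so (T1) fails with probability at most $2ne^{-\ell/2}$. The initial rates lie in $[1,n]$, so (T2) fails with probability at most $ne^{-\ell}+1/\ell!$. Since $|\Gamma|\le3n^3e^{\ell/2}$, condition (T3) fails with probability at most $6n^5e^{-\ell/2}$. Altogether, a run is typical with probability at least $1-n^{-A}$.

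The third lemma is deterministic. Given a constant $C_0\ge1$, define for real $s\in[\kappa_0,n]$
$$d(s)=\max\Big\{\frac s{\log s},\,8\ell\Big\},\qquad\alpha(s)=\Big(1+\frac{4d(s)}s\Big)\log_2\big(C_0d(s)\big),$$
$$M(s)=n^5\exp\Big(\int_s^n\alpha(t)\frac{dt}t\Big).$$

**Lemma 4.4.** *If $C_0$ is a large enough absolute constant, then in every typical run and for all $\kappa_0\le\kappa\le n$,*
$$\mu_\kappa\le M(\kappa)\qquad\text{and}\qquad\mu_\kappa^2x_\kappa\le d(\kappa)M(\kappa).\tag{4.4}$$

*Proof of Proposition 4.1.* Where $d(t)=8\ell$ we have $t\le\ell^2$ and $\alpha(t)=O(\log\ell)$. Elsewhere $\alpha(t)=\log_2t-\log_2\log t+O(1)$. Integrating,
$$\log M(\kappa_0)\le\Psi(n)+O(\log n).$$

Consider a typical run. By Lemma 4.4, the total weight at stage $\kappa_0$ is at most $n+\sum_{s>\kappa_0}\mu_s\le2nM(\kappa_0)$. The total weight at most doubles in a round, so $\mu_2\le2^{\kappa_0+1}nM(\kappa_0)$. By (T1),
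$$L=Y_2\ge e^{-\ell/2}/\mu_2\ge e^{-\Psi(n)-O(\ell)}.$$
Since $\ell=O(\log n)$ for fixed $A$, the proof is complete. ∎

### 4.2. Proof of Lemma 4.2: Relating the differences to the transform

By Lemma 2.1(ii), in an $x$-valid round $s$ we have $\mathbb P(Y_s>x\mid\mathcal G^x_s)=e^{-\mu_sx}$. Hence
$$\mathbb E\big[\exp(\mathbf 1_{\{Y_s<x\}})\mid\mathcal G_s^x\big]=1+(e-1)(1-e^{-\mu_sx})\le\exp\big(2(1-e^{-\mu_sx})\big)$$
and
$$\mathbb E\big[\exp(\tfrac12\mu_sx\mathbf 1_{\{Y_s>x\}})\mid\mathcal G_s^x\big]\le1+e^{-\mu_sx/2}\le\exp\big(e^{-\mu_sx/2}\big).$$

Both $\mu_s$ and the validity of round $s$ are $\mathcal G^x_s$-measurable, while $\mathbf 1_{\{Y_s>x\}}$ is $\mathcal G^x_{s-1}$-measurable. Summing only over the $x$-valid rounds of $I$, the variables
$$\exp\sum_s\Big[\mathbf 1_{\{Y_s<x\}}-2(1-e^{-\mu_sx})\Big],\qquad\exp\sum_s\Big[\tfrac12\mu_sx\mathbf 1_{\{Y_s>x\}}-e^{-\mu_sx/2}\Big]$$
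therefore have expectation at most 1. By Markov's inequality, each exceeds $e^\ell$ with probability at most $e^{-\ell}$. ∎

### 4.3. Proof of Lemma 4.3: Bounding stretches of small rates

Let $N_y(s)$ count the alive numbers of rate at most $y$ at stage $s$. They form a top segment of the list, and $\mu_s\le y$ exactly when $N_y(s)\ge1$. A round never decreases the rate of a surviving number, which has the following consequences.

- If $N_y(s)\ge2$, the round removes two counted numbers and creates at most one, so $N_y(s-1)\le N_y(s)-1$.
- If $N_y(s)=1$, only the new number can be counted at stage $s-1$, and only if that stage is stalled.
- If $N_y(s)=0$, the count stays zero.

On the event of Lemma 3.2, the left-hand side of (4.3) is therefore at most $N_y(u)+\ell$.

Given $\mathcal F_u$, the top $i$ spacings at stage $u$ are independent exponentials with rates at most $\lambda_{u-i+1}$. A sum of $i$ independent standard exponentials falls below $i/2$ with probability at most $(\sqrt e/2)^i\le e^{-i/6}$. Thus, outside an event of probability $n^2e^{-\ell}$,
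$$x_u\ge\frac{i}{2\lambda_{u-i+1}}\qquad\text{for all $u$ and all }6\ell\le i\le u.$$
Taking $i=N_y(u)$ shows that $N_y(u)\le\max\{6\ell,2yx_u\}$, and (4.3) follows. ∎

### 4.4. Proof of Lemma 4.4: Closing the recursion

We first record the properties of $M$ that we need. On $[\kappa_0,n]$ the function $d(s)$ is nondecreasing, while $d(s)/s$ is nonincreasing and at most $\frac12$.

**Claim 4.5.** *The functions $M$ and $dM$ are nonincreasing and at least $n^5$. Moreover,*
$$M(s)\le M(u)\,(s/u)^{-\log u}\qquad\text{for }\kappa_0\le u\le s\le n,\tag{4.5}$$
$$M(\kappa)\ge C_0\,d(\kappa)M(u)\qquad\text{for }\kappa\ge\kappa_0,\ \ 2\kappa-d(\kappa)\le u\le n.\tag{4.6}$$

*Proof.* Since $\kappa_0$ is large, $\alpha(t)\ge\log_2(t/\log t)\ge\log t\ge1$. This gives the first assertion and (4.5).

For (4.6), put $\delta=d(\kappa)/\kappa\le\frac12$. For $t\in[\kappa,(2-\delta)\kappa]$ we have $\alpha(t)\ge(1+2\delta)\log_2(C_0d(\kappa))$. By concavity, $\log(2-\delta)\ge(1-\delta)\log2$. As $(1+2\delta)(1-\delta)\ge1$, the integral of $\alpha(t)/t$ over this interval is at least $\log(C_0d(\kappa))$. ∎

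*Proof of Lemma 4.4.* We use downward induction on $\kappa$. None of the implicit constants below depends on $C_0$.

The case $\kappa=n$ follows from (T2). At a stalled stage, $\mu_\kappa=\mu_{\kappa+1}$ and $x_\kappa\le x_{\kappa+1}$, so (4.4) is inherited from stage $\kappa+1$ by Claim 4.5. Assume then that $\kappa<n$ is regular.

*Step 1: choosing the point of evaluation.* By (2.1) and (T1),
$$\mu_\kappa x_\kappa\le nx_\kappa+n\ell .\tag{4.7}$$
If $x_\kappa\ge1/n$, then (4.7) and $x_\kappa\le n\ell$ show that both $\mu_\kappa$ and $\mu_\kappa x_\kappa$ are at most $2n^2\ell$. In this case (4.4) follows from $M\ge n^5$.

Suppose now that $x_\kappa<1/n$. By (T1) and (4.7),
$$Y_\kappa\ge \frac{e^{-\ell/2}}{\mu_\kappa}\ge\frac{e^{-\ell/2}x_\kappa}{1+n\ell}>\eta x_\kappa .$$
The total weight never exceeds $n2^n$, so we also have $x_\kappa\ge Y_\kappa\ge e^{-2n}$.

Let $x$ be the largest point of $\Gamma$ below $x_\kappa$. Then $x\ge(1-\eta)x_\kappa$, so $x$ lies strictly between the two largest alive numbers. By Lemma 2.2(i), every round $s>\kappa$ is $x$-valid. Also, of all the numbers that have appeared so far, exactly $\kappa-1$ are smaller than $x$.

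*Step 2: counting.* Put $d=d(\kappa)\ge8\ell$ and $u=\lceil2\kappa-d\rceil$, so that $\kappa<u\le2\kappa$. Split the past rounds into *early* and *late* ones:
$$I=\{s:u\le s\le n\},\qquad J=\{s\le n:\kappa<s<u\}.$$
Let $D=\#\{s\in I:Y_s<x\}$ and $G=|I|-F_I(x)$.

By (T2), fewer than $\ell$ inputs are below $x$. Hence at least $\kappa-1-D-\ell$ late differences are below $x$, and
$$0\le\#\{s\in J:Y_s>x\}\le u-2\kappa+D+\ell\le D-\tfrac34d.\tag{4.8}$$
In particular $D\ge\frac34d$, so $I$ is nonempty and $u\le n$. Since $D\le2G+\ell$ by (4.1), we obtain
$$G\ge d/4,\qquad D\le3G.\tag{4.9}$$

*Step 3: the transform of the early rates.* Set $X=xM(u)$ and $\theta=x\mu_u$. By the induction hypothesis, $\theta\le X$. By monotonicity, the induction hypothesis and (4.5),
$$\mu_sx\le\min\big\{\theta,\ X(s/u)^{-\log u}\big\}\qquad(s\in I).$$
We also have
$$\sum_{s\ge u}(s/u)^{-(\log u)/4}\lesssim \frac u{\log u}\le d(u)\le2d.$$

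Recall that $G=\sum_{s\in I}(1-e^{-\mu_sx})$. Apply first $1-e^{-t}\le t^{1/4}$. Then apply $1-e^{-t}\le t^{1/2}$, bounding the minimum above by the geometric mean. This gives
$$G\lesssim dX^{1/4},\qquad G\lesssim d(\theta X)^{1/4}.\tag{4.10}$$
Together with (4.9), these imply
$$X\gtrsim1,\qquad\theta\gtrsim1/X.\tag{4.11}$$

*Step 4: the transform of the late rates.* We now use the second half of (4.4) at stage $u$. With (4.11) it gives
$$\frac{x_u}x\le\frac{d(u)M(u)}{x\mu_u^2}=\frac{d(u)X}{\theta^2}\lesssim dX^3.$$
By (4.3), for every $y\ge1$ the number of $s\in J$ with $\mu_sx\le y$ is therefore $\lesssim y\,dX^3$. Summing over integers $y$,
$$F_J(x/4)\lesssim dX^3\sum_{y\ge1}ye^{-(y-1)/4}\lesssim dX^3.\tag{4.12}$$

*Step 5: the new rate.* By (2.1) and $nx\le1$,
$$\mu_\kappa x\le1+\sum_{s>\kappa}\mu_sx\,\mathbf 1_{\{Y_s>x\}}.$$
Let $y_0=1+12\max\{0,\log X\}$ and $K=\{s>\kappa:\mu_sx>y_0\}$. The set $K$ is an interval because the rates are monotone. We split the sum into three parts.

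- Early rounds outside $K$ contribute at most $2y_0G$, since $t\le2y_0(1-e^{-t})$ for $0\le t\le y_0$.
- Late rounds outside $K$ contribute at most $y_0D\le3y_0G$, by (4.8) and (4.9).
- Rounds in $K$ contribute at most $2F_K(x/2)+2\ell$, by (4.2).

For the last part, (4.12) gives
$$F_K(x/2)\le|K\cap I|+e^{-y_0/4}F_J(x/4)\lesssim G+d.$$
Adding the three parts and using (4.9)–(4.11), we obtain
$$\mu_\kappa x\lesssim y_0G\lesssim y_0\,dX^{1/4}\lesssim d\sqrt X .$$

Since $1/x=M(u)/X$ and $x_\kappa\le2x$, it follows that
$$\mu_\kappa\lesssim \frac{d\,M(u)}{\sqrt X}\lesssim d\,M(u),\qquad\mu_\kappa^2x_\kappa\le\frac{2(\mu_\kappa x)^2}x\lesssim d^2M(u).$$
Choose $C_0$ larger than both implicit constants. Then (4.6) yields (4.4) at stage $\kappa$, which completes the induction. ∎

## 5. From the exponential model to independent inputs

Combine Proposition 3.1, Markov's inequality and Proposition 4.1. For every $A>0$ we obtain a $C$ such that, for all large $n$ and all admissible rates,
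$$\mathbb P\big(|\log(1/L)-\Psi(n)|>C\log n\big)\le n^{-A}.\tag{5.1}$$
The same two propositions give $\mathbb EL=e^{-\Psi(n)+O(\log n)}$.

### 5.1. Proof of Theorem 1.1

Take all initial rates equal to 1, and let $T$ be $S_n$ plus an independent standard exponential. The vector $(S_1/T,\dots,S_n/T)$ has the law of $n$ sorted uniform variables and is independent of $T$.

LDM commutes with scaling, so $L=TL_n$ with $L_n$ independent of $T$. Thus $\mathbb EL=(n+1)\mathbb EL_n$, which proves the first assertion. The second follows from (5.1) applied with $A+1$, since $T\in[n/2,2n]$ outside an event of exponentially small probability. ∎

### 5.2. Proof of Theorem 1.2

For a general density the spacings are not independent exponentials. However, their law is close enough to such a model in relative entropy.

**Lemma 5.1.** *Let $f$ be as in Theorem 1.2, and let $P$ be the law of $n$ sorted samples from $f$. There are rates $\lambda_1,\dots,\lambda_n$ with the following properties:*

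*(i) the rates $\lambda_i/\lambda_n$ are admissible, and $f(0+)\le\lambda_n\le nf(0+)$;*

*(ii) the law $P^*$ of a list with independent exponential spacings of these rates satisfies $D(P\,\|\,P^*)\le5(1+\log n)$.*

*Proof.* Let $H(x)=-\log\int_x^\infty f$, $Q=H^{-1}$ and $\psi=\log Q'$. Since the hazard rate is nondecreasing, $\psi$ is nonincreasing. Since $f$ is nonincreasing, $\psi(\tau)+\tau=-\log f(Q(\tau))$ is nondecreasing. So $\psi$ is 1-Lipschitz, and $\psi(0)=-\log f(0+)$.

Put $r_i=n-i+1$, $T_i=H(S_i)$ and $T_0=0$. By Rényi's representation of exponential order statistics [7], the variables $E_i=r_i(T_i-T_{i-1})$ are independent standard exponentials under $P$. Define
$$\tau_i=\mathbb ET_{i-1}=\sum_{r=r_i+1}^n\frac1r,\qquad\lambda_i=r_ie^{-\psi(\tau_i)}.$$
For $i<n$ we have
$$\frac{\lambda_{i+1}}{\lambda_i}\le\Big(1-\frac1{r_i}\Big)e^{1/r_i}\le1,\qquad\lambda_i-\lambda_{i+1}\le e^{-\psi(\tau_i)}\le\lambda_n.$$
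Together with $\tau_n\le\log n$, this proves (i).

The density of $P$ is $\prod_ir_ie^{-E_i-\psi(T_i)}$. Writing $U_i=\psi(T_{i-1})-\psi(\tau_i)$, we get
$$\log\frac{dP}{dP^*}=\sum_i\Big[\psi(\tau_i)-\psi(T_i)-E_i+\lambda_i(S_i-S_{i-1})\Big]\le\sum_i\Big[\frac{E_i}{r_i}-U_i+E_i(e^{U_i}-1)\Big].$$
Here we used the Lipschitz bound on $\psi$ and the inequality $S_i-S_{i-1}\le e^{\psi(T_{i-1})}E_i/r_i$.

As $E_i$ is independent of $U_i$, the $i$th term has mean $1/r_i+\mathbb E[e^{U_i}-1-U_i]$. Let $\Delta_i=T_{i-1}-\tau_i$. Then $|U_i|\le|\Delta_i|$, so
$$e^{U_i}-1-U_i\le e^{\Delta_i}+e^{-\Delta_i}-2.$$
Finally,
$$\mathbb Ee^{\pm\Delta_i}=\prod_{r=r_i+1}^n\frac{e^{\mp1/r}}{1\mp1/r}\le\exp\Big(\sum_{r>r_i}r^{-2}\Big)\le e^{1/r_i}\le1+\frac2{r_i}.$$
The $i$th term therefore has mean at most $5/r_i$, and summing over $i$ proves (ii). ∎

*Proof of Theorem 1.2.* Fix $A>0$ and let $B$ be the event $|\log(1/L_n)-\Psi(n)|>C\log n$. Rescaling the list by $\lambda_n$ changes $\log L_n$ by $O(\log n)$. So Lemma 5.1(i) and (5.1) give $P^*(B)\le n^{-A}$ for a suitable $C$.

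The standard entropy inequality and Lemma 5.1(ii) now give, for large $n$,
$$P(B)\le\frac{D(P\,\|\,P^*)+\log2}{\log(1/P^*(B))}\le\frac6A .$$
Taking $A=6/\varepsilon$ completes the proof. ∎
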